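\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmi}{Theorem}
\renewcommand{\thethmi}{\Alph{thmi}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathbb F}
\newcommand{\err}{\mathrm{err}}
\newcommand{\rH}{\mathrm H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\bq}{\mathbf q}
\newcommand{\ba}{\boldsymbol\alpha}

\begin{document}

\title{Entropy and the first-order theory of Bernoulli shifts}
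\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that entropy can be a first-order property. For a finitely generated linear group of the form $F_2\times F_2\times\Delta$, with $\Delta$ solvable, two Bernoulli shifts are elementarily equivalent if and only if they are conjugate. Over a free group, on the other hand, all Bernoulli shifts are elementarily equivalent.

The proof constructs a single local constraint whose approximate solutions carry out arbitrarily long computations. It also shows that the Bernoulli shifts of the first group have unstable theories, and that their existential theory is not computable.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Gamma$ be a countably infinite group and let $(B,\mu_B)$ be a standard Borel space with a probability measure which is not a point mass. The \textbf{Bernoulli shift} with base $B$ is the action of $\Gamma$ on $(B^\Gamma,\mu_B^\Gamma)$ by translation of the coordinates. Its \textbf{entropy} is the Shannon entropy of $\mu_B$, a number in $(0,\infty]$. If $\Gamma$ has an element of infinite order, Bernoulli shifts of equal entropy are conjugate, by theorems of D.~Ornstein and A.~Stepin \cite{Orn,Ste}. If $\Gamma$ is sofic, the converse holds by theorems of L.~Bowen and of D.~Kerr and H.~Li \cite{Bow,KL}.

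There are three natural ways to relax conjugacy of probability measure-preserving (pmp) actions. Two actions are \textbf{approximately conjugate} if any finite subset of $\Gamma$ can be intertwined, outside a set of arbitrarily small measure, by an isomorphism of the underlying spaces. They are \textbf{elementarily equivalent} if their measure algebras, with the automorphisms coming from $\Gamma$, give the same value to every sentence of continuous logic \cite{BBHU}. This amounts to having conjugate ultrapowers. They are \textbf{weakly equivalent} if this is only required of existential sentences. Thus
\[
\text{conjugate}\Rightarrow\text{approximately conjugate}\Rightarrow\text{elementarily equivalent}\Rightarrow\text{weakly equivalent}.
\]
M.~Ab\'ert and B.~Weiss \cite{AW} proved that all Bernoulli shifts of a given group are weakly equivalent. Entropy is therefore lost somewhere along this chain, and we ask where.

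For amenable groups it is lost at the first step. More generally, G.~Elek \cite{Elek} showed that hyperfinite actions with the same invariant random subgroup are approximately conjugate. A.~Giraud \cite{Gir}, extending work of A.~Berenstein and C.~W.~Henson, showed that their theory is complete, model complete and stable. Beyond the hyperfinite case, model companions have been constructed for free groups \cite{BHI} and approximately treeable groups \cite{GST}. A.~Aaserud and S.~Popa \cite{AP} studied the rigidity of approximate conjugacy. T.~Ibarluc\'ia and T.~Tsankov \cite{IT} proved that strongly ergodic distal actions are classified by their theories. To our knowledge, no two Bernoulli shifts of the same group were known to have different theories.

Let $\Delta\le\mathrm{GL}_3(\F_2(\mathsf t))$ be the solvable group generated by the elementary matrices $e_{12}(1)$, $e_{23}(1)$ and by $\mathrm{diag}(1,\mathsf t,1)$. Our main result is:

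\begin{thmi}\label{A}
Let $\Lambda_1,\Lambda_2$ be finitely generated non-amenable sofic groups and let $\Gamma=\Lambda_1\times\Lambda_2\times\Delta$. Two Bernoulli shifts of $\Gamma$ are elementarily equivalent if and only if they have the same entropy, that is, if and only if they are conjugate.
\end{thmi}

For $\Lambda_1=\Lambda_2=F_2$, the group $\Gamma$ is linear. Different entropies are separated by $\forall\exists\forall\exists$ sentences. Non-amenability alone does not suffice for such a result, as the following much easier theorem shows.

\begin{thmi}\label{B}
For any countable group $G$, all Bernoulli shifts of $G*\Z$ are approximately conjugate. In particular, all Bernoulli shifts of a free group are elementarily equivalent.
\end{thmi}

To recognize small entropy, a sentence should say that every partition can be computed from some partition of small entropy. The obstacle is that the computation may use arbitrarily many translates, whereas a sentence uses a fixed number of them and ignores sets of small measure. Section~\ref{sec:tests} overcomes this by packing an infinite sequence of local constraints, of growing size and accuracy, into a single one. This already shows that the tame picture of \cite{Gir} can fail for Bernoulli shifts.

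\begin{thmi}\label{C}
Let $\Gamma$ be as in Theorem~\ref{A}. The theory of any Bernoulli shift of $\Gamma$ is unstable. Moreover, no algorithm approximates, to a prescribed precision, the values that it gives to existential sentences.
\end{thmi}

The method draws on ideas from theoretical computer science. Constraints that simulate themselves go back to P.~G\'acs \cite{Gacs} (see also \cite{DRS}). The recursion in Section~\ref{sec:towers} follows the compression scheme behind $\mathrm{MIP}^*=\mathrm{RE}$ \cite{MIP}. Amplifying errors and then reducing the alphabet is I.~Dinur's strategy \cite{Din}, and we use her assignment testers as a black box. Our amplification uses two commuting expanding directions, as in \cite{DELLM} and in spectral gap rigidity \cite{Popa}. Finally, Section~\ref{sec:schemes} adapts J.~Kilian's use of Merkle trees \cite{Kil}. No cryptographic assumption is needed, because a Bernoulli shift cannot produce collisions for a suitable local hash function (Lemma~\ref{hash}).

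\section{Local tests on Bernoulli shifts}\label{sec:tests}

\subsection{Colorings and tests}

Until Section~\ref{sec:free}, $\Gamma$ is as in Theorem~\ref{A} and $(X,\mu)$ is any Bernoulli shift of $\Gamma$. \emph{No constant, test or formula below depends on $X$.} Fix finite symmetric generating sets $S_1,S_2,S_3$ of the three factors, each containing $1$, and let $S$ be their union.

The Koopman representation of $\Lambda_i$ on $\mathrm L^2_0(X)$ is contained in a multiple of the regular representation. By Kesten's theorem there is $\rho\in(0,1)$ such that the operators
\[
M_if(x)=\frac1{|S_i|}\sum_{s\in S_i}f(sx)\qquad(i=1,2)
\]
have norm at most $\rho$ on $\mathrm L^2_0(X)$.

Let $z_j=e_{13}(\mathsf t^j)=[e_{12}(\mathsf t^j),e_{23}(1)]$. These elements are central in $\Gamma$, the group $Z_j=\langle z_1,\dots,z_j\rangle$ is isomorphic to $(\Z/2\Z)^j$, and $z_j$ is an explicit word of length $O(j)$. For $q\in\{0,1\}^m$ we write $q\cdot_jx=z_{j+1}^{q_1}\cdots z_{j+m}^{q_m}x$. Strings of bits are added modulo $2$.

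\begin{definition}
A \textbf{coloring} of \textbf{width} $a$ is a measurable map $u\colon X\to\{0,1\}^a$. We put $d(u,v)=\mu(u\neq v)$, and we let $L_j$ be the set of $Z_j$-invariant colorings of all widths. A \textbf{block code} of $u$ is a coloring $x\mapsto f((u(gx))_{g\in G})$, where the \textbf{window} $G\subseteq\Gamma$ is finite. A \textbf{$(j,m)$-address} is a coloring $\alpha\in L_j$ of width $m$ such that $\alpha(q\cdot_jx)=\alpha(x)+q$ for all $q$.
\end{definition}

Addresses exist, because the finite group $Z_{j+m}$ acts essentially freely. A $(j,m)$-address $\alpha$ is uniformly distributed and independent of $L_{j+m}$. It identifies each $f\in L_j$ with the family of its \textbf{slices}
\[
f^q(x)=f((\alpha(x)+q)\cdot_jx),\qquad q\in\{0,1\}^m.
\]
These belong to $L_{j+m}$, they can be prescribed arbitrarily, and $f(x)=f^{\alpha(x)}(x)$.

\begin{lemma}\label{round}
\begin{enumerate}
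\item If $u(sx)=u(x)$ for all $s\in S_1$ outside a set of measure $\eps$, then $u$ is within $\eps/(1-\rho)$ of a constant.
\item If $u\in L_j$ and $d(u,u\circ z_{j+i})\le\eps$ for $1\le i\le m$, then $u$ is within $m\eps$ of an element of $L_{j+m}$.
\item If $\alpha\in L_j$ satisfies the address identity for each basis vector $q$ outside a set of measure $\eps$, then $\alpha$ is within $m\eps$ of a $(j,m)$-address.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p_c=\mu(u=c)$. Then
\[
1-\eps\le\sum_c\langle M_11_{u=c},1_{u=c}\rangle\le\sum_cp_c^2+\rho\Big(1-\sum_cp_c^2\Big),
\]
and $1-\max_cp_c\le1-\sum_cp_c^2$. This proves the first point. For the second, $u$ is within $m\eps$ of each of its $Z_{j+m}$-translates, and we take a most frequent value on each orbit. For the third, apply the second to the sum of $\alpha$ and an address.
\end{proof}

We will also use the following deformation. Let $\widetilde X$ be the Bernoulli shift with base $B\times B\times[0,1]$. For $\tau\in[0,1]$, let $\pi_\tau\colon\widetilde X\to X$ be the factor map which replaces each coordinate $(b,b',r)$ by $b'$ if $r<\tau$ and by $b$ otherwise. The maps $\pi_0$ and $\pi_1$ are independent. For every coloring $u$, the path $\tau\mapsto u\circ\pi_\tau$ is continuous for $d$, as one sees by approximating $u$ by functions of finitely many coordinates.

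\begin{definition}
A \textbf{test} $\cT$ of width $a$ consists of words $g_1,\dots,g_r$ over $S$ and a Boolean circuit with $ar$ inputs. Its \textbf{size} is the length of its description, which is at least $a$. It \textbf{accepts} $u$ at $x$ if the circuit accepts $(u(g_1x),\dots,u(g_rx))$. The \textbf{error} $\err_\cT(u)$ is the measure of the set where $u$ is rejected, and $u$ \textbf{solves} $\cT$ if the error is $0$. A sequence of tests $(\cT_j)$ is \textbf{polynomial} if $\cT_j$ can be computed in time polynomial in $j$.
\end{definition}

We regard a tuple of colorings as one coloring, and we describe tests by listing the conditions they impose at $x$. We will constantly use the inequality $|\err_\cT(u)-\err_\cT(v)|\le r\,d(u,v)$.

\subsection{Amplification}

We write $u|_a$ for the first $a$ bits of $u$.

\begin{lemma}\label{amp}
There are a constant $C$ and an algorithm which, given $\ell\geq1$, $a$, and a test $\cT$ of size $N$ and width at least $a$, produces in time $N^{O(1)}2^{O(\ell)}$ a test $\cT^+$ on pairs $(v,U)$. It reads only $v(x)$ and $(U(sx))_{s\in S}$, and for every $j$:
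\begin{enumerate}
\item If $u\in L_j$ solves $\cT$, then $(u|_a,U)$ solves $\cT^+$ for some $U\in L_j$.
\item If $(v,U)\in L_j$ has error $\eps\le1/(C\ell)$, then there is $u\in L_j$ such that $\err_\cT(u)\le CN\ell^2\rho^{2\ell}\eps$ and $d(u|_a,v)\le|S|^{2\ell}\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $G$ be the set of prefixes of the words $g_1,\dots,g_r$ of $\cT$. For tuples $b,b'$ indexed by $G$ and $s\in S$, let $R_s(b,b')$ say that the circuit accepts $(b_{g_1},\dots,b_{g_r})$ and that $b_{gs}=b'_g$ whenever $gs\in G$. If $u$ solves $\cT$, then $\bar u(x)=(u(gx))_{g\in G}$ satisfies $R_s(\bar u(x),\bar u(sx))$.

The coloring $U$ consists of arrays $U^{i,i'}$ indexed by pairs of words in $S_1^i\times S_2^{i'}$, for $\max(i,i')=\ell$. Their intended value is $U^{i,i'}(x)[g,h]=\bar u(ghx)$. The test $\cT^+$ requires, for all indices:
\begin{itemize}
\item $U^{i+1,\ell}(x)[gs,h]=U^{i,\ell}(sx)[g,h]$ for $s\in S_1$;
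\item $U^{\ell,i+1}(x)[g,hs]=U^{\ell,i}(sx)[g,h]$ for $s\in S_2$;
\item $R_s(U^{0,\ell}(x)[h],U^{0,\ell}(sx)[h])$ for $s\in S_1\cup S_3$;
\item $R_s(U^{\ell,0}(x)[g],U^{\ell,0}(sx)[g])$ for $s\in S_2$;
\item $v(x)=(U^{0,\ell}(x)[1^\ell])_\varnothing|_a$.
\end{itemize}
The intended values satisfy these conditions, because the factors of $\Gamma$ commute.

For the second point, let $E$ be the set where $(v,U)$ is rejected. Put
\[
\phi=\sum_{i=0}^\ell(M_1^iM_2^\ell+M_1^\ell M_2^i)1_E,
\]
and call $y$ good if $\phi(y)<1/10$. The function $\phi$ has mean $(2\ell+2)\eps\le1/20$ and variance at most $(2\ell+2)^2\rho^{2\ell}\eps$. So the bad points have measure $O(\ell^2\rho^{2\ell}\eps)$.

Let $r_y(g)=U^{\ell,0}(g^{-1}y)[g]$ and $c_y(h)=U^{0,\ell}(h^{-1}y)[h]$. Both equal $U^{\ell,\ell}((gh)^{-1}y)[g,h]$, unless $E$ contains a point $(g'h)^{-1}y$ or $(gh')^{-1}y$ with $g'$ a prefix of $g$ or $h'$ a prefix of $h$. For independent uniform $g$ and $h$, this has probability at most $\phi(y)$. So at a good point there is a value $\bar u(y)$ which each of $r_y$ and $c_y$ takes with probability more than $9/10$. Put $\bar u=0$ at bad points and $u=\bar u_\varnothing$. Since $Z_j$ is central, $u\in L_j$.

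Suppose that $y$ and $sy$ are good and $s\in S_1\cup S_3$. Some $h$ satisfies $c_y(h)=\bar u(y)$, $c_{sy}(h)=\bar u(sy)$ and $h^{-1}y\notin E$, since each condition fails with probability less than $1/10$. As $s$ commutes with $h$, we get $R_s(\bar u(y),\bar u(sy))$. The case $s\in S_2$ is symmetric. Hence $\cT$ accepts $u$ at $x$ whenever $gx$ is good for every suffix $g$ of every $g_i$. This gives the first bound. Finally, $v(y)=u(y)|_a$ when $\phi(y)=0$, and $\mu(\phi>0)\le|S|^{2\ell}\eps$.
\end{proof}

\subsection{Compression}

Amplification makes a test larger. We now shrink it by spreading its data over the orbits of a finite central subgroup. We need the existence of assignment testers, a strong form of the PCP theorem.

\begin{proposition}[{\cite{Din}}]\label{dinur}
There are constants $t_0\in\N$ and $c_1>0$ and a polynomial-time algorithm which turns a Boolean circuit into a list of constraints, each on at most $t_0$ Boolean variables, with the following properties. The variables include the inputs of the circuit. Every accepted input extends to an assignment satisfying all constraints. An assignment whose input part differs from every accepted input in a proportion at least $\delta\le1$ of its bits violates a proportion at least $c_1\delta$ of the constraints.
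\end{proposition}

The next lemma lays these constraints out on a cube, in the manner of \cite{PS}. Two points of a cube are neighbors if they differ in one coordinate.

\begin{lemma}\label{cube}
There is a constant $c_2$ with the following property. Let $\cC$ be a circuit of size $N$ with inputs $v\in\{0,1\}^a$ and $U_s\in\{0,1\}^{a'}$, $s\in S$. Let $m\geq c_2\log N$ and $Q=\{0,1\}^m$. In time $2^{O(m)}$ one can compute circuits $(\theta_q)_{q\in Q}$ of size at most $b$, where $b$ is a fixed polynomial in $a+m$. They apply to $v$, to strings $F_s\in\{0,1\}^Q$ and to a map $W\colon Q\to\{0,1\}^b$. The circuit $\theta_q$ reads only $v$, the bits $F_s(q)$, and the values of $W$ at $q$ and its neighbors. Moreover, there are maps $\mathrm{enc}\colon\{0,1\}^{a'}\to\{0,1\}^Q$ and $\mathrm{dec}\colon\{0,1\}^Q\to\{0,1\}^{a'}$ such that:
\begin{enumerate}
\item If $\cC$ accepts $(v,(U_s))$, then for some $W$ all the $\theta_q$ accept $(v,(\mathrm{enc}\,U_s),W)$.
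\item If a proportion at most $1/b$ of the $\theta_q$ reject $(v,(F_s),W)$, then $\cC$ accepts $(v,(\mathrm{dec}\,F_s))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a linear code $E\colon\{0,1\}^{a'}\to\{0,1\}^L$, constructible in polynomial time, whose relative distance is at least an absolute constant $c>0$ \cite{Jus}. We may assume that $L$ is a power of $2$. Consider the strings made of $A=a+|S|$ blocks of length $L$, namely the constant blocks $v_1,\dots,v_a$ and the blocks $E(U_s)$, for which $\cC$ accepts $(v,(U_s))$. Apply Proposition~\ref{dinur} to a circuit recognizing them.

Attach to each $q\in Q$ a constraint and a position $i(q)\le L$, both as evenly as possible. Put $(\mathrm{enc}\,U)(q)=E(U)(i(q))$, and let $\mathrm{dec}$ be nearest codeword decoding. The point $q$ needs at most $A+t_0$ variables: those of its constraint, and position $i(q)$ of each block.

Let $2^l$ be the least power of $2$ above $2(A+t_0)$, and let $Q^+=Q\times\{0,1\}^l$. Label distinct points above $q$ by the variables that $q$ needs. At most half of $Q^+$ is used. So we can label further points to make the number of occurrences of each label a power of $2$. Sorting the label classes by decreasing size gives a permutation of $Q^+$ which sends each class onto a subcube. By Bene\v s's theorem \cite{Ben}, this permutation can be written, in polynomial time, as $\sigma_r\circ\dots\circ\sigma_1$, where $r=2(m+l)-1$ and each permutation $\sigma_i$ sends every point to itself or to a neighbor.

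The value $W(q)$ lists the restrictions of $r+1$ functions $W^0,\dots,W^r\colon Q^+\to\{0,1\}$ to the points $p$ above $q$. The circuit $\theta_q$ checks that:
\begin{itemize}
\item $W^i(\sigma_ip)=W^{i-1}(p)$ for $1\le i\le r$;
\item $W^r(p)=W^r(p')$ for every neighbor $p'$ in the same subcube;
\item the values that $W^0$ gives to the variables needed by $q$ satisfy its constraint and agree with $v_1,\dots,v_a$ and $(F_s(q))_s$.
\end{itemize}
The first point is clear.

Suppose that a proportion $\eta$ of the circuits reject. As in Lemma~\ref{round}(2), $W^r$ is within $(m+l)\eta$ of a function which is constant on each subcube. So $W^0$ is within $(r+m+l)\eta$ of a function induced by one assignment of the variables. Put $\eta'=(1+2^l(r+m+l))\eta$. For all but a proportion $\eta'$ of the points $q$, this assignment satisfies the constraint of $q$ and agrees with $v$ and $(F_s(q))_s$. It therefore violates a proportion at most $2\eta'$ of the constraints. Each of its blocks is then within $2A\eta'/c_1$ of the corresponding block of an accepted string. If $\eta\le1/b$ for a suitable polynomial $b$, that string encodes $v$ and $(\mathrm{dec}\,F_s)_s$.
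\end{proof}

\begin{proposition}[Compression]\label{comp}
For every large enough integer $K$, there are a polynomial $P$ and an algorithm with the following properties. Given a program $e$ and integers $n\geq1$, $a$, $J$, the algorithm outputs in time $P=P(|e|+n+a+J)$ a test $\mathrm{Comp}(e,n,a,J)$ on pairs $(v,w)$, where $v$ has width $a$. Suppose that $|e|\le n$ and that $e$ outputs within $2^n$ steps a test $\cT$ of width at least $a$. Then:
\begin{enumerate}
\item If $u\in L_{J+Kn}$ solves $\cT$, then $(u|_a,w)$ solves $\mathrm{Comp}(e,n,a,J)$ for some $w\in L_J$.
\item If $(v,w)\in L_J$ has error $\eps<2^{-Kn}/P$, then there is $u\in L_{J+Kn}$ such that $\err_\cT(u)\le P2^{-3n}\eps$ and $d(u|_a,v)\le P2^{Kn}\eps$.
\end{enumerate}
\end{proposition}

\begin{proof}
We let $P$ increase from line to line. Fix an integer $C_0$ with $\rho^{2C_0}\le2^{-4}$. Consider a one-tape Turing machine which, on input $(e,n,a)$, does the following. It runs $e$, applies Lemma~\ref{amp} with $\ell=C_0n$, applies Lemma~\ref{cube} to the circuit of $\cT^+$ with a cube of dimension $m'=C_1n$, and prints the circuits $\theta_q$. For suitable constants $C_1\le C_2$, this is possible and takes less than $2^{C_2n}$ steps. Let $K\geq2C_2+2$ satisfy $2^K\geq|S|^{2C_0}$, and put $m=Kn$.

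\medskip\noindent\emph{The table.} The list $(\theta_q)$ is too long to be written into the new test, so we characterize it by local rules. Use the reflected Gray code on each half of the coordinates to identify $\{0,1\}^m$ with a grid of pairs $(i,\tau)$. Adjacent points of the grid are then neighbors in the cube, and the indices $i<2^{m'}$ correspond to the points $q\in\{0,1\}^{m'}$. Cut the tape into blocks of polynomial length, long enough to contain the input or one circuit. Arrange that $\theta_q$ is printed in the block corresponding to $q$, and that the configuration stays fixed afterwards.

A table $\Theta^*$ assigns to each $(i,\tau)$ a block of tape, with the state and the position of the head if the head is there, and an output field. We impose the following rules.
\begin{itemize}
\item The row $\tau=0$ is the initial configuration.
\item Consecutive rows obey the transition function.
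\item The output field does not change when a coordinate other than the first $m'$ is flipped.
\item In the last row, for $i<2^{m'}$, the output field equals the content of the block.
\end{itemize}
The rules at a point involve only that point, its entry and the entries of its neighbors, and a single circuit of size $P$ checks them. They have exactly one solution. Its output field at $(q',q'')\in\{0,1\}^{m'}\times\{0,1\}^{m-m'}$ is $\theta_{q'}$.

\medskip\noindent\emph{The test.} The coloring $w$ consists of a coloring $\alpha$ of width $m$, of colorings $\Theta$, $F$, $W$, and of colorings $f_{s,i}$ for $s\in S$ and $0\le i\le m$. Write $o_s(x)=\alpha(x)+\alpha(sx)$ and $f_{s,m}=(\Theta_s,F_s)$. The conditions at $x$ are:
\begin{itemize}
\item[(a)] $\alpha(q\cdot_Jx)=\alpha(x)+q$ and $v(q\cdot_Jx)=v(x)$ for every basis vector $q$;
\item[(b)] $f_{s,0}(x)=(\Theta,F)(sx)$ and $f_{s,i}(x)=f_{s,i-1}(z_{J+i}^{o_s(x)_i}x)$ for $1\le i\le m$;
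\item[(c)] $\Theta_s(x)=\Theta(x)$ for $s\in S$;
\item[(d)] $\Theta(x)$ and $(\Theta(z_{J+i}x))_{i\le m}$ satisfy the rules of the table at $\alpha(x)$;
\item[(e)] the circuit in the output field of $\Theta(x)$ accepts $v(x)$, $(F_s(x))_s$, $W(x)$ and $(W(z_{J+i}x))_{i\le m'}$.
\end{itemize}
With a universal circuit for (e), this test can be written in time $P$, without running $e$.

If $\alpha$ is a $(J,m)$-address, then $o_s\in L_{J+m}$, and the maps $x\mapsto z_{J+i}^{o_s(x)_i}x$ preserve $\mu$. In that case (b) determines the $f_{s,i}$, and in terms of slices it gives
\begin{equation}\label{align}
\Theta_s^q(x)=\Theta^q(sx),\qquad F_s^q(x)=F^q(sx).
\end{equation}
To prove the first point, take an address $\alpha$ and let $\Theta=\Theta^*\circ\alpha$ for the correct table. Let the slices of $F$ and $W$ at $(q',q'')$ be the values at $q'$ given by Lemmas~\ref{amp}(1) and~\ref{cube}(1).

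\medskip\noindent\emph{The second point.} By Lemma~\ref{round}, after a change on a set of measure $P\eps$ we may assume that $\alpha$ is an address and that $v\in L_{J+m}$. By induction on $i$, a further change of measure $P\eps$ makes (b) exact. The error is now at most $P\eps$.

By (c), \eqref{align} and Lemma~\ref{round}(1) applied to each slice, $\Theta$ is within $P\eps$ of $\Theta^*\circ\alpha$ for some table $\Theta^*$. The proportion of points where this table breaks a rule is at most $P\eps<2^{-m}$. So it is the correct table.

For $q''\in\{0,1\}^{m-m'}$, put $\mathbf F(x)=(F^{(q',q'')}(x))_{q'}$ and $\mathbf W(x)=(W^{(q',q'')}(x))_{q'}$. By (e) and \eqref{align}, we can fix $q''$ so that $\theta_{q'}$ rejects $(v(x),(\mathbf F(sx))_s,\mathbf W(x))$ with probability at most $P\eps$ over $(x,q')$. Let $U=\mathrm{dec}\,\mathbf F\in L_{J+m}$. Markov's inequality and Lemma~\ref{cube}(2) give $\err_{\cT^+}(v,U)\le P\eps$. We conclude by Lemma~\ref{amp}(2), since $2^n\rho^{2\ell}\le2^{-3n}$ and $|S|^{2\ell}\le2^{Kn}$.
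\end{proof}

\subsection{Infinitely many tests in one}\label{sec:towers}

\begin{theorem}\label{tower}
For every $k\geq1$ there is $\lambda\in(1/2,1)$ with the following property. Let $(\cR_j)_{j\geq0}$ be a polynomial sequence of tests, where $\cR_j$ applies to pairs of colorings of widths $a_j,a_{j+1}$ and is solved by $(0,0)$. For every $\eta>0$ there are a test $\cS$ and $\eps>0$ such that:
\begin{enumerate}
\item If $p_j\in L_{kj}$ is a sequence which is eventually $0$ and each $(p_j,p_{j+1})$ solves $\cR_j$, then $(p_0,w)$ solves $\cS$ for some $w$.
\item If $\err_\cS(p_0,w)\le\eps$, then $p_0$ extends to a sequence $p_j\in L_{kj}$ such that $\err_{\cR_j}(p_j,p_{j+1})\le\eta\lambda^j$ for all $j$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $K$ in Proposition~\ref{comp} to be a multiple of $k$, and let $\lambda=2^{-1/(2K)}$. Put $j_1=0$ and $j_{n+1}=j_n+Kn/k$. Then $\lambda^j\geq2^{-n^2/2}$ for $j\le j_{n+1}$.

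Given a program $\mathsf M$, let $e_n$ be the program ``run $\mathsf M$ on $n$''. Define a test $\cS_n$ on tuples $u_n=(p_{j_n},\dots,p_{j_{n+1}},\phi,w)$, where $\phi$ has width one, by the following conditions.
\begin{itemize}
\item $\phi(sx)=\phi(x)$ for $s\in S_1$.
\item If $\phi(x)=0$, then $p_{j_n}(x)=0$.
\item If $\phi(x)=1$, then for $j_n\le j<j_{n+1}$ the test $\cR_j$ accepts $(p_j,p_{j+1})$ and $p_j(z_ix)=p_j(x)$ for $i\le kj$. In addition, $\mathrm{Comp}(e_{n+1},n,a_{j_{n+1}},kj_n)$ accepts $(p_{j_{n+1}},w)$.
\end{itemize}
This test is computed from $(\mathsf M,n)$ in time polynomial in $|\mathsf M|+n$. By Kleene's recursion theorem, we can choose $\mathsf M$ so that it outputs $\cS_n$ on input $n$, in time polynomial in $n$. Since $|e_{n+1}|=O(\log n)$, Proposition~\ref{comp} applies with $\cT=\cS_{n+1}$ for all $n\geq n_0$, provided that $n_0$ is large.

The test $\cS$ applies to $(p_0,\dots,p_{j_{n_0}-1},u_{n_0})$. It imposes $\cR_j$ and the $Z_{kj}$-invariance of $p_j$ for $j<j_{n_0}$, together with $\cS_{n_0}$ and the $Z_{kj_{n_0}}$-invariance of $u_{n_0}$.

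For the first point, take $u_n=0$ for some $n\geq n_0$ with $p_{j_n}=0$. Then construct $u_{n-1},\dots,u_{n_0}$ with $\phi=1$, using Proposition~\ref{comp}(1).

For the second, Lemma~\ref{round}(2) lets us make the invariances in $\cS$ exact, without changing $p_0$. If $\eps$ is small, we then have the required bounds for $j<j_{n_0}$, and $\err_{\cS_{n_0}}(u_{n_0})\le2^{-n_0^2}$. Suppose inductively that $u_n\in L_{kj_n}$ has error at most $2^{-n^2}$ and begins with the coloring $p_{j_n}$ already chosen. Its bit $\phi$ is within $2^{-n^2}/(1-\rho)$ of a constant.

If this constant is $0$, put $p_j=0$ for all $j>j_n$ and stop. If it is $1$, Proposition~\ref{comp}(2) gives $u_{n+1}\in L_{kj_{n+1}}$ with
\[
\err_{\cS_{n+1}}(u_{n+1})\le n^{O(1)}2^{-3n-n^2}\le2^{-(n+1)^2}.
\]
Replace $p_{j_{n+1}}$ by the first component of $u_{n+1}$, and round the intermediate $p_j$ into $L_{kj}$. In both cases, for $j_n\le j<j_{n+1}$, the error of $\cR_j$ is at most $2^{O(n)-n^2}$. This is less than $\eta\lambda^j$ when $n_0$ is large.
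\end{proof}

\subsection{Streams}

Theorem~\ref{tower}(2) leaves two problems. The sequence may be infinite, and it may depend on $w$. We solve both by letting part of $p_j$ be an error-correcting encoding of part of $p_{j+1}$.

Fix $\ell$ with $\rho^{2\ell}\le1/448$, and let $T=S_1^\ell$. For all $k$ at least some $k_0$, there is a map $\chi\colon(\{0,1\}^2)^T\to\{0,1\}^{\{0,1\}^k}$ with the following two properties.
\begin{itemize}
\item Each $\chi(\sigma)$ has a proportion of ones in $[1/3,2/3]$.
\item For $\sigma\neq\sigma'$, all translates of $\chi(\sigma)$ and $\chi(\sigma')$ by the group $\{0,1\}^k$ differ in at least a third of the positions.
\end{itemize}
A random map has these properties, by Hoeffding's inequality. Fix $k\geq k_0$, such a map $\chi$, and $\lambda$ as in Theorem~\ref{tower}. Fix also widths $w_j=2(j+2C)^C$, for an integer $C\geq1$. They satisfy $w_{j+1}<2w_j$.

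\begin{definition}
A one-bit coloring $u\in L_{kj}$ \textbf{encodes} a two-bit coloring $v\in L_{k(j+1)}$ at $x$ if $(u(q\cdot_{kj}x))_{q\in\{0,1\}^k}$ is a translate of $\chi((v(gx))_{g\in T})$. A coloring $y$ of width $w_j$ encodes a coloring $y'$ of width $w_{j+1}$ at $x$ if, for each $i\le w_{j+1}/2$, its $i$-th bit encodes the $i$-th pair of bits of $y'$. The last bit of $y$ plays no part in this and is called its \textbf{flag}.
\end{definition}

Using an address, one sees that every $y'\in L_{k(j+1)}$ is encoded everywhere by some $y\in L_{kj}$. To decode an arbitrary one-bit $u\in L_{kj}$, let $\sigma(x)$ be the first $\sigma$ for which a translate of $\chi(\sigma)$ is nearest to $(u(q\cdot_{kj}x))_q$. Then take the first most frequent value of $\sigma(g^{-1}x)[g]$, $g\in T$. Doing this bit by bit defines a block code $D_jy\in L_{k(j+1)}$ of width $w_{j+1}$. We write $\|y-\tilde y\|$ for the largest distance between corresponding bits of $y$ and $\tilde y$.

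\begin{lemma}\label{decode}
Let $\delta\le1/28$. If $y$ encodes $y'$ outside a set of measure $\delta$, and $\tilde y\in L_{kj}$ satisfies $\|y-\tilde y\|\le\delta$, then $\|D_j\tilde y-y'\|\le\delta/4$.
\end{lemma}

\begin{proof}
Consider one bit of $\tilde y$ and the corresponding pair $v$ of bits of $y'$. By Markov's inequality, $\sigma(x)=(v(gx))_g$ outside a set $E$ of measure at most $7\delta\le1/4$. Decoding can fail only where $M_1^\ell1_E\geq1/2$. By Chebyshev's inequality, this set has measure at most $16\rho^{2\ell}\cdot7\delta\le\delta/4$.
\end{proof}

\begin{definition}
A \textbf{$\delta$-stream} of \textbf{height} $n\in\N\cup\{\infty\}$ is a sequence of colorings $y_j\in L_{kj}$ of widths $w_j$, for integers $0\le j\le n$, such that:
\begin{itemize}
\item for $j<n$, outside a set of measure $\delta\lambda^j$, $y_j$ encodes $y_{j+1}$ and has flag $1$;
\item if $n<\infty$, then $y_n$ has flag $0$ outside a set of measure $\delta\lambda^n$.
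\end{itemize}
\end{definition}

Every $y_n\in L_{kn}$ of width $w_n$ and flag $0$ is the last term of a $0$-stream.

\begin{lemma}\label{stream}
Let $0<\delta\le1/112$.
\begin{enumerate}
\item Two $\delta$-streams with $\|y_0-\tilde y_0\|\le\delta$ have the same height and satisfy $\|y_j-\tilde y_j\|\le\delta\lambda^j$.
\item Every $\delta$-stream has finite height.
\item Let $(y_j)_{j\le n}$ be a $0$-stream. If $c_j\in L_{kj}$, $c_0=y_0$ and $d(c_{j+1},D_jc_j)\le\delta\lambda^j$ for $j<n$, then $\|c_n-y_n\|\le4\delta\lambda^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
The inequalities in the first and third points follow by induction from Lemma~\ref{decode}, since $\lambda>1/2$. For the first, note that both $y_{j+1}$ and $\tilde y_{j+1}$ are within $\delta\lambda^j/4$ of $D_j\tilde y_j$. Comparing flags then shows that the heights agree.

Suppose that $(y_j)$ has infinite height. Choose $r$ such that
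\[
\|y_0\circ\pi_{i/r}-y_0\circ\pi_{(i+1)/r}\|\le\delta\qquad\text{for all }i<r.
\]
The first point, applied in $\widetilde X$, gives $\|y_j\circ\pi_0-y_j\circ\pi_1\|\le r\delta\lambda^j$, which tends to $0$. This is impossible, because these two colorings are independent and their first bits have mean in $[1/4,3/4]$.
\end{proof}

Let $(\cR_j)$ and $(\cF_j)$ be polynomial sequences of tests, on pairs $(p_j,p_{j+1})$ and $(y_j,p_j)$ respectively. A \textbf{$\delta$-tower} is a $\delta$-stream $(y_j)$ of finite height $n$, together with colorings $p_j\in L_{kj}$, $j\le n$, such that
\[
\err_{\cR_j}(p_j,p_{j+1})\le\delta\lambda^j\quad(j<n),\qquad\err_{\cF_n}(y_n,p_n)\le\delta\lambda^n.
\]

\begin{proposition}\label{finite}
For $0<\delta\le1/112$, there are a test $\cS$ and $\eps>0$ with the following properties. If a $0$-tower starts at $(y_0,p_0)$, then $(y_0,p_0,w)$ solves $\cS$ for some $w$. If $\err_\cS(y_0,p_0,w)\le\eps$, then a $\delta$-tower starts at $(y_0,p_0)$.
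\end{proposition}

\begin{proof}
Apply Theorem~\ref{tower} to triples $(\omega_j,y_j,p_j)$, where $\omega_j$ has width one, with the following conditions.
\begin{itemize}
\item $\omega_{j+1}(x)$ is the product of $\omega_j(x)$ and the flag of $y_j(x)$, and $\omega_{j+1}(sx)=\omega_{j+1}(x)$ for $s\in S_1$.
\item If $\omega_{j+1}(x)=1$, then $y_j$ encodes $y_{j+1}$ and $\cR_j$ accepts.
\item If $\omega_j(x)=1$ and $\omega_{j+1}(x)=0$, then $\cF_j$ accepts.
\end{itemize}
Substitute $\omega_0=1$ in the resulting test. A $0$-tower, followed by zeros, gives an exact sequence. Conversely, in a sequence given by Theorem~\ref{tower}(2), each $\omega_j$ is within $O(\eta\lambda^j)$ of a constant. Let $n\le\infty$ be the first index at which the constant for $\omega_{n+1}$ is $0$. If $\eta$ is small, $(y_j)_{j\le n}$ is a $\delta$-stream. Then $n$ is finite by Lemma~\ref{stream}(2), and we have a $\delta$-tower.
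\end{proof}

\subsection{Hashing}

Over a non-amenable group, a local linear map can reduce the width and still be injective on finitely supported configurations \cite{Bar}. We need a version for all measurable colorings. Its proof combines expander codes \cite{SS} with an overlap gap argument in the spirit of \cite{GS,ABS}.

\begin{lemma}\label{hash}
For all $r,b_0\geq1$ there are $b\geq b_0$, $\delta_0>0$ and a block code $(\kappa,u)\mapsto\Phi_\kappa(u)$, where $\kappa$, $u$ and $\Phi_\kappa(u)$ have widths $1$, $rb$ and $b$, with the following property. If $\mu(\kappa=1)\in[1/3,2/3]$ and $d(\Phi_\kappa(u),\Phi_\kappa(u'))\le\delta_0$, then
\[
d(u,u')\le d(\Phi_\kappa(u),\Phi_\kappa(u')).
\]
\end{lemma}

\begin{proof}
Write $|v|=\mu(v\neq0)$. Fix $l_0$ with $\rho^{l_0}\le1/10$, and let $Av(x)=(v(gx))_{g\in S_1^{l_0}}$. The Cauchy--Schwarz inequality applied to $M_1^{l_0}1_{v\neq0}$ gives $|Av|\geq|v|/(|v|+10^{-2})$. Hence
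\begin{equation}\label{bundle}
|Av|\le1/2\quad\Longrightarrow\quad|v|\le|Av|/50.
\end{equation}

Let $I=S_1^l$ and $b'=\lfloor|I|/(4r|S_1|^{l_0})\rfloor$. By the Gilbert--Varshamov bound, there is $c\in(0,1)$ such that for all large $l$ some linear map $\Psi\colon\F_2^I\to\F_2^{b'}$ kills no nonzero vector of weight less than $c|I|$. Take $l$ so large that also $\rho^l\le c/4$ and $b=2b'|S_1|^{l_0}\geq b_0$. For $v\colon X\to\F_2^I$, put $v^*(x)[g]=v(g^{-1}x)[g]$ and $\partial v=(\Psi v,\Psi v^*)$.

Let $E,E^*$ be the supports of $v,v^*$, and let $\theta\le|I||v|$ be the larger of their measures. If $x\in E$ and $\partial v(x)=0$, then $M_1^l1_{E^*}(x)\geq c$. The same holds with $E$ and $E^*$ exchanged. Thus
\[
c(\theta-|\partial v|)\le\langle1_E,M_1^l1_{E^*}\rangle\le\theta^2+\rho^l\theta.
\]
With $\delta_0=c/(4|I|)$, it follows that
\begin{equation}\label{gap}
|v|\le\delta_0\quad\Longrightarrow\quad|v|\le2|\partial v|.
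\end{equation}

Since $2rb\le|I|$, we can define $\Phi_\kappa(u)=A\partial(\kappa u,(1-\kappa)u,0,\dots,0)$. Let
\[
v=(\kappa(u+u'),(1-\kappa)(u+u'),0,\dots,0),
\]
and suppose that $\eta=|A\partial v|\le\delta_0$. On $\widetilde X$, put $v_\tau=v\circ\pi_0+v\circ\pi_\tau$. By \eqref{bundle}, $|\partial v_\tau|\le\eta/25$. By \eqref{gap}, the continuous function $\tau\mapsto|v_\tau|$ avoids $(2\eta/25,\delta_0]$. It vanishes at $0$, so $|v_1|\le\eta$. Since $\pi_0$ and $\pi_1$ are independent, $v$ is within $\eta$ of a constant. Each bit of $v$ vanishes on a set of measure at least $1/3>\eta$, so this constant is $0$. Therefore $d(u,u')=|v|\le\eta$.
\end{proof}

\section{Model theory of Bernoulli shifts}

\subsection{Instability and undecidability}

A coloring of width $a$ is an $a$-tuple of elements of the measure algebra. For any test $\cT$, the number $\err_\cT(u)$ is the measure of a Boolean combination of translates of these elements, so it is a quantifier-free formula. Suprema and infima over colorings of a fixed width are quantifiers.

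\begin{proof}[Proof of Theorem~\ref{C}]
Apply Proposition~\ref{finite} with $\cF_j$ always accepting, and with $\cR_j$ saying that $p_{j+1}=D_jp_j$ and that $p_j$ has flag $1$. Put $\psi(y,p)=\inf_w\err_\cS(y,p,w)$, and let $y^{(n)}$ be the first term of a $0$-stream of height $n$. If $n\le n'$, then $\psi(y^{(n)},y^{(n')})=0$. If $n>n'$, then $\psi(y^{(n)},y^{(n')})\geq\eps$. Indeed, by Lemma~\ref{stream}, a $\delta$-tower starting at this pair would have height $n$, and its coloring $p_{n'}$ would have flag $0$ on most of $X$. So $\psi$ has the order property.

Next, given a Turing machine $\mathsf N$, let $\cR_j$ always accept and let $\cF_j$ accept if and only if $\mathsf N$ halts within $j$ steps. Proposition~\ref{finite} gives $\cS$ and $\eps$ such that the existential sentence $\inf_u\err_\cS(u)$ has value $0$ if $\mathsf N$ halts, and value at least $\eps$ otherwise. Both $\cS$ and a rational such $\eps$ are computable from $\mathsf N$. Indeed, the recursion theorem is effective, and in the proof of Theorem~\ref{tower} the running time of $\mathsf M$ is bounded by a fixed polynomial in $n+|\mathsf N|$. From this bound one computes $n_0$, and then $\eps$. An algorithm approximating existential sentences would thus decide the halting problem.
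\end{proof}

\subsection{Exponentially many unknowns}\label{sec:schemes}

With two more quantifiers, the last level of a tower can hold exponentially many unknowns. We keep $k\geq k_0$ fixed.

\begin{definition}
A \textbf{scheme} consists of a polynomial sequence $(\cR_j)$ of tests on pairs $(p_j,p_{j+1})$, a polynomial $N$ with positive integer values, and tests $\cE_{n,\iota}$ for $n\in\N$ and $\iota\in\{0,1\}^{N(n)}$. The test $\cE_{n,\iota}$ applies to $p_n$ and to a list of members of a family $(t_\nu)_{\nu\in\{0,1\}^{N(n)}}$ of one-bit colorings. The test and the list must be computable from $(n,\iota)$ in time polynomial in $n$, and the words of the test must depend only on $n$.

An \textbf{$\eta$-run} of height $n\in\N$ consists of colorings $p_j\in L_{kj}$, $j\le n$, and $t_\nu\in L_{kn}$, for which $\cR_j$ has error at most $\eta(j+1)^{-4}$ for $j<n$ and every $\cE_{n,\iota}$ has error at most $\eta(n+1)^{-4}$.
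\end{definition}

\begin{theorem}\label{scheme}
For every scheme and $\eta>0$, there are a non-negative $\exists\forall\exists$ formula $\varphi$ and $\eps>0$ with the following properties. If a $0$-run starts at $p_0$, then $\varphi(p_0)=0$. If $\varphi(p_0)<\eps$, then an $\eta$-run starts at $p_0$.
\end{theorem}

\begin{proof}
The first quantifier will fix a hash of the whole family $(t_\nu)$. The second will choose $\iota$, and the third will reveal the members needed by $\cE_{n,\iota}$.

\medskip\noindent\emph{Openings.} Take $\Phi$ from Lemma~\ref{hash} with $r=2$, and write $N=N(n)$. Given $\kappa$ and $(t_\nu)$, let $R_\nu=(t_\nu,0,\dots,0)$ for $|\nu|=N$, and $R_\nu=\Phi_\kappa(R_{\nu0},R_{\nu1})$ for shorter strings. We call $R_\varnothing$ the root. An opening of a coloring $R$ at $\nu\in\{0,1\}^N$ is a sequence of pairs $(m_i^0,m_i^1)_{1\le i\le N}$, subject to the equations
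\[
\Phi_\kappa(m_1^0,m_1^1)=R,\qquad\Phi_\kappa(m_{i+1}^0,m_{i+1}^1)=m_i^{\nu_i}\quad(i<N).
\]
Its value is the first bit of $m_N^{\nu_N}$. The root of $(t_\nu)$ has an opening at each $\nu$ with value $t_\nu$.

Suppose that $\mu(\kappa=1)\in[1/3,2/3]$, and that two openings of $R$ at $\nu$ satisfy each equation outside a set of measure $\theta\le\delta_0/(2N)$. By Lemma~\ref{hash} and induction on $i$, their values are within $2N\theta$ of each other.

\medskip\noindent\emph{The formula.} Let $\cE'_{n,\iota}$ be the test on $(p_n,\kappa,R,O)$ saying that $O$ consists of openings of $R$ at the indices listed by $\cE_{n,\iota}$, and that $\cE_{n,\iota}$ accepts $p_n$ and their values. We pad $O$ so that its width depends only on $n$. Take the exponent in the widths $w_j$ large enough, and apply Proposition~\ref{finite} with $(p_j,c_j,O_j)$ in place of $p_j$. Between consecutive levels, we impose $\cR_j$ and $c_{j+1}=D_jc_j$.

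For the final test $\cF_n$, read $y_n$ as a tuple $(\hat p,\kappa,R,\dots)$, and let $\iota(x)$ be the first $N$ bits of $c_n(x)$. The conditions are:
\begin{itemize}
\item $\hat p(x)=p_n(x)$ and $\kappa(z_{kn+1}x)\neq\kappa(x)$;
\item if $\iota(gx)=\iota(x)$ for all the words $g$ of the tests $\cE'_{n,\cdot}$, then $\cE'_{n,\iota(x)}$ accepts $(p_n,\kappa,R,O_n)$ at $x$.
\end{itemize}
These tests form a polynomial sequence, again by means of a universal circuit. For $\delta$ to be chosen below, we obtain $\cS$ and $\eps$, and we put
\[
\varphi(p_0)=\inf_{y_0}\ \sup_{c_0}\ \inf_{O_0,w}\ \err_\cS(y_0,p_0,c_0,O_0,w).
\]

\medskip\noindent\emph{From runs to the formula.} Given a $0$-run of height $n$, let $\kappa$ be a $(kn,1)$-address and let $R$ be the root. Take a $0$-stream ending at $(p_n,\kappa,R,0,\dots,0)$. For each $\iota$, let $O^\iota$ consist of the correct openings. Any $c_0$ determines $c_1,\dots,c_n$, and setting $O_n(x)=O^{\iota(x)}(x)$ gives a $0$-tower. So $\varphi(p_0)=0$.

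\medskip\noindent\emph{From the formula to runs.} Let $y_0$ witness $\varphi(p_0)<\eps$, so that every $c_0$ yields a $\delta$-tower. Fix the tower obtained for $c_0=0$, with height $n$ and data $p_0,\dots,p_n,\kappa,R$. For each $\iota\in\{0,1\}^N$, let $c_0$ be the first term of a $0$-stream of height $n$ ending at the constant $(\iota,0,\dots,0)$. By Lemma~\ref{stream}, the resulting tower also has height $n$. Bit by bit, its $y_n$ is within $\delta\lambda^n$ of that of the fixed tower, and its $c_n$ is within $4\delta\lambda^n$ of $(\iota,0,\dots,0)$. Thus there is $O^\iota\in L_{kn}$ with
\[
\err_{\cE'_{n,\iota}}(p_n,\kappa,R,O^\iota)\le P(n)\delta\lambda^n,
\]
where the polynomial $P$ does not depend on $\delta$ or $\iota$.

For each $\nu$ which occurs in some list, let $t_\nu$ be the value of one opening at $\nu$ found in some $O^\iota$. Put $t_\nu=0$ otherwise. If $\delta$ is small, then $2N(n)P(n)\delta\lambda^n\le\delta_0$ for every $n$. All the openings at $\nu$ then have values within $2NP(n)\delta\lambda^n$ of $t_\nu$. So every $\cE_{n,\iota}$ has error at most $P'(n)\delta\lambda^n$, for another polynomial $P'$. Since $\lambda<1$, a small enough $\delta$ makes this an $\eta$-run, whatever $n$ is.
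\end{proof}

\subsection{The proof of Theorem A}

We write $\rH$ for Shannon entropy, in bits. The following counting argument, of the kind introduced in \cite{Bow}, is our only use of soficity.

\begin{lemma}\label{count}
Let $\zeta$ be a coloring which depends only on the coordinate at the identity. If $u_i\in L_{j_i}$ for $1\le i\le r$, and $\zeta^\sharp$ is a block code of $(u_1,\dots,u_r)$, then
\[
\rH(\zeta)\le\rH(\zeta\mid\zeta^\sharp)+\sum_i2^{-j_i}\rH(u_i).
\]
\end{lemma}

\begin{proof}
By continuity, we may assume that each $u_i\in L_{j_i}$ depends on finitely many coordinates. Let $\Omega$ run through a sofic approximation of $\Gamma$, and label its points independently according to $\mu_B$. The local rules then define random variables $\zeta_o$ and $u_{i,o}$ for $o\in\Omega$. Applying the block code to the latter defines $\zeta^\sharp_o$. Outside a vanishing proportion of $\Omega$, these variables have the same joint law as on $X$, and the points fall into free $Z_{j_i}$-orbits on which $u_{i,o}$ is constant. Since the $\zeta_o$ are independent,
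\begin{align*}
|\Omega|\,\rH(\zeta)&\le\sum_o\rH(\zeta_o\mid\zeta^\sharp_o)+\sum_i\rH((u_{i,o})_{o\in\Omega})\\
&\le|\Omega|\Big(\rH(\zeta\mid\zeta^\sharp)+\sum_i2^{-j_i}\rH(u_i)+o(1)\Big).\qedhere
\end{align*}
\end{proof}

\begin{theorem}\label{det}
For all $a\geq1$ and $\gamma>0$, there are $\eps>0$ and a non-negative $\exists\forall\exists$ formula $\psi(\xi,\zeta)$, on colorings of width $a$, such that:
\begin{enumerate}
\item If $\zeta$ is measurable with respect to the factor generated by $\xi$, then $\psi(\xi,\zeta)=0$.
\item If $\psi(\xi,\zeta)<\eps$ and $\zeta$ depends only on the coordinate at the identity, then $\rH(\zeta)\le\rH(\xi)+\gamma$.
\end{enumerate}
\end{theorem}

\begin{proof}
We define a scheme whose unknowns include the slices of $(\xi,\zeta)$ along $Z_{kn}$. At level $n$, tests are large enough to evaluate a block code on these slices. To certify that they are the slices of the given pair, we hash the pair $n$ times, once level by level and once slice by slice, and we compare the results.

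\medskip\noindent\emph{The scheme.} Choose $k\geq k_0$ so large that the indicator of a set of measure $2^{-k}$ has entropy at most $\gamma/8$. Let $V=\{0,1\}^k$. Take $\Phi$ from Lemma~\ref{hash} with $r=2^k$ and $b\geq2a$, and let $G$ be its window. For a string $u$ of $b$ bits, write $u'$ for the first $a$ bits and $u''$ for the next $a$ bits. List the words over $S$ by increasing length as $g_1,g_2,\dots$. Put $r(j)=\lfloor a^{-1}\log_2(j+1)\rfloor$ and $G_j=G\cup\{g_1,\dots,g_{r(j)}\}$.

The coloring $p_j$ has the following fields: $u_j$ of width $b$; $\kappa_j$ of width one; $\alpha_j$ and $o^j_{g,i}$, for $g\in G_j$ and $i<j$, with values in $V$; and the table $f_j$ of a function $\{0,1\}^{ar(j)}\to\{0,1\}^a$. Its width is polynomial in $j$. So we can fix $n_1$ such that this width is at most $2^{kj}\gamma/4$ for all $j\geq n_1$. Let
\[
\bar u_j(x)=\big(u_j((\alpha_j(x)+q)\cdot_{kj}x)\big)_{q\in V}.
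\]
The test $\cR_j$ requires, for $q\in V$, $g\in G$ and $i<j$,
\begin{gather*}
\alpha_j(q\cdot_{kj}x)=\alpha_j(x)+q,\qquad u_{j+1}=\Phi_{\kappa_j}(\bar u_j),\qquad\kappa_{j+1}=\kappa_j,\\
o^{j+1}_{g,i}=o^j_{g,i},\qquad o^{j+1}_{g,j}(x)=\alpha_j(x)+\alpha_j(gx).
\end{gather*}

At height $n$, write $\kappa$, $o_{g,i}$ and $f$ for the fields of $p_n$. The unknowns are the bits of colorings $t_j[\bq]$ and $t_j^{g,i}[\bq]$ of width $b$, where $0\le j\le i\le n$, $g\in G_n$ and $\bq=(q_j,\dots,q_{n-1})\in V^{n-j}$. In the expression $\bq+o_{g,i}(x)$, the addition takes place in the coordinate $q_i$. There is one test $\cE_{n,\iota}$ for each instance of the following conditions, and the remaining tests always accept.
\begin{itemize}
\item[(E1)] $t_j^{g,n}[\bq](x)=t_j[\bq](gx)$, and $t_j^{g,i}[\bq](x)=t_j^{g,i+1}[\bq+o_{g,i}(x)](x)$ for $j\le i<n$.
\item[(E2)] For $j<n$, $t_{j+1}[\bq](x)$ is the value of the local rule of $\Phi$ on the pattern
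\[
g\longmapsto\big(\kappa(gx),(t_j^{g,j+1}[q,\bq](x))_{q\in V}\big),\qquad g\in G.
\]
\item[(E3)] $t_0[\bq](x)''=f(x)\big((t_0^{g_l,0}[\bq](x)')_{l\le r(n)}\big)$.
\item[(E4)] $t_n[\varnothing](x)=u_n(x)$, $\kappa(z_{kn+1}x)\neq\kappa(x)$, and $n\geq n_1$.
\end{itemize}
Each instance involves polynomially many unknowns, so this is a scheme. When (E1) holds exactly, it gives
\begin{equation}\label{shift}
t_j^{g,i}[\bq](x)=t_j[\bq+o_{g,i}(x)+\dots+o_{g,n-1}(x)](gx).
\end{equation}
Let $\varphi$ and $\eps$ be given by Theorem~\ref{scheme} for a small $\eta$. Let $\psi(\xi,\zeta)$ be the infimum of $\varphi(p_0)$ over all $p_0$ with $u_0=(\xi,\zeta,0,\dots,0)$.

\medskip\noindent\emph{The first point.} Since $\psi$ is continuous, we may assume that $\zeta$ is a block code of $\xi$. Take $n\geq n_1$ such that its window is represented among $g_1,\dots,g_{r(n)}$, and let $f$ be constantly equal to its rule. Let $(\alpha_0,\dots,\alpha_{n-1},\kappa)$ be a $(0,kn+1)$-address. Then $\kappa$ and the colorings $o_{g,i}=\alpha_i+\alpha_i\circ g$ lie in $L_{kn}$, and we use them at every level. Put $u_{j+1}=\Phi_\kappa(\bar u_j)$. Let $t_j[\bq](x)$ be the value of $u_j$ at the points of $Z_{kn}x$ where $(\alpha_j,\dots,\alpha_{n-1})=\bq$, and define the other unknowns by \eqref{shift}. This is a $0$-run.

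\medskip\noindent\emph{The second point.} Take an $\eta$-run of height $n$. By (E4), $n\geq n_1$ and $\mu(\kappa=1)\in[1/3,2/3]$. Below, implied constants do not depend on $n$, $j$ or $\eta$. By Lemma~\ref{round}(3), we may assume that each $\alpha_j$, $j<n$, is a $(kj,k)$-address, at the cost of multiplying the errors by a constant. Summing the errors of the copying conditions, we get
\begin{gather}
d(u_{j+1},\Phi_\kappa(\bar u_j))=O(\eta(j+1)^{-3}),\label{real}\\
d(o_{g,i},\alpha_i+\alpha_i\circ g)=O(\eta(i+1)^{-3})\qquad(g\in G).\label{offset}
\end{gather}
For fixed $x$, each map $\bq\mapsto\bq+o_{g,i}(x)$ is a bijection. So for given $j,g,i$, equation \eqref{shift} fails with probability at most $\eta(n+1)^{-3}$ over $(x,\bq)$.

Put $\ba_j=(\alpha_j,\dots,\alpha_{n-1})$ and $u_j^*(x)=t_j[\ba_j(x)](x)$. The coloring $\ba_j$ is uniform and independent of $L_{kn}$. Hence we may substitute $\ba_j(x)$ for a random $\bq$ in (E2), (E3) and \eqref{shift} without changing the probability of failure. The slices of $u_j^*$ with respect to $\alpha_j$ are $\bar u_j^*(x)=(t_j[q,\ba_{j+1}(x)](x))_{q\in V}$. So (E2), \eqref{shift} and \eqref{offset}, summed over $i>j$, give
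\begin{equation}\label{virtual}
d(u^*_{j+1},\Phi_\kappa(\bar u_j^*))=O(\eta(j+1)^{-2}).
\end{equation}
By (E4), $d(u_n,u_n^*)\le\eta$. By \eqref{real}, \eqref{virtual} and Lemma~\ref{hash},
\[
d(u_j,u_j^*)\le d(\bar u_j,\bar u_j^*)\le d(u_{j+1},u^*_{j+1})+O(\eta(j+1)^{-2}),
\]
as long as the right-hand side is at most $\delta_0$. The series converges, so for small $\eta$ downward induction gives $d(u_0,u_0^*)=O(\eta)$.

Let $\xi^*=(u_0^*)'$ and
\[
\zeta^\sharp(x)=f(x)\Big(\big(t_0[\ba_0(x)+o_{g_l,0}(x)+\dots+o_{g_l,n-1}(x)](g_lx)'\big)_{l\le r(n)}\Big).
\]
Then $d(\xi,\xi^*)=O(\eta)$. By (E3) and \eqref{shift}, also $d(\zeta,\zeta^\sharp)=O(\eta)$. Now $t_0[\bq](y)'$ is the value of $\xi^*$ at the unique point of $Z_{kn}y$ where $\ba_0=\bq$. Moreover, each $\alpha_j$ is a block code of $1_{\alpha_j=0}\in L_{kj}$. So $\zeta^\sharp$ is a block code of $\xi^*$, of these indicators, and of $p_n\in L_{kn}$. Lemma~\ref{count} yields
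\[
\rH(\zeta)\le\rH(\zeta\mid\zeta^\sharp)+\rH(\xi^*)+\sum_{j\geq0}2^{-kj}\frac\gamma8+\frac\gamma4.
\]
Entropy is uniformly continuous on colorings of a fixed width. So the right-hand side is at most $\rH(\xi)+\gamma$ when $\eta$ is small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
The group $\Gamma$ has an element of infinite order. So Bernoulli shifts of equal entropy are conjugate \cite{Orn,Ste}, and hence elementarily equivalent.

Let $X$ and $X'$ have entropies $h<h'\le\infty$. By the same result, we may assume that $X$ has a finite base. Choose $\gamma>0$ and a coloring $\zeta_0$ of $X'$, depending only on the coordinate at the identity, with $\rH(\zeta_0)>h+2\gamma$. Take $a$ such that both $\zeta_0$ and the coordinate $\xi_0$ of $X$ at the identity can be written with $a$ bits. With $\psi$ and $\eps$ as in Theorem~\ref{det}, consider
\[
\sigma=\sup_\zeta\ \inf_\xi\ \max\big(\psi(\xi,\zeta),\ \rH(\xi)-h\big).
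\]
This is a sentence, because $\rH(\xi)$ is a continuous function of the measures of the color classes.

The coloring $\xi_0$ generates $X$ and has entropy $h$, so $\sigma$ has value $0$ in $X$. In $X'$, no $\xi$ satisfies both $\psi(\xi,\zeta_0)<\eps$ and $\rH(\xi)<h+\gamma$. So there $\sigma$ has value at least $\min(\eps,\gamma)>0$.
\end{proof}

\subsection{Free products}\label{sec:free}

Lemma~\ref{amp} relies on commuting non-amenable subgroups. In a free product, deleting a few edges disconnects the orbits, and entropy can be hidden behind the deleted edges. The argument below is related to the co-induction arguments of \cite{Ste,Bow2}.

\begin{proof}[Proof of Theorem~\ref{B}]
Let $\Gamma=G*\langle c\rangle$, with $c$ of infinite order, and fix an enumeration of $\Gamma$. By \cite{Orn,Ste}, any two Bernoulli shifts can be written as $Y\times B^\Gamma$ and $Y\times B'^\Gamma$, where $Y$ is a Bernoulli shift of small entropy and neither base is a point mass. Fix an isomorphism $B^\N\to B'^\N$ of atomless probability spaces. Since $Y$ is essentially free, a point of $Y\times B^\Gamma$ can be seen as a point $y\in Y$ together with a labeling of its orbit by $B$. The group moves $y$ and keeps the labeling.

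Let $E\subseteq Y$ have small positive measure. On each orbit, consider the Schreier graph of $G\cup\{c\}$, and delete the edges $(e,ce)$ for $e\in E$. Let $C$ be the component of $y$. It meets $E$ almost surely, because $c$ acts ergodically on $Y$. For $e\in C\cap E$, the edge $(e,ce)$ separates an infinite set $A_e$ from $C$ in the Schreier graph, and the sets $A_e$ are pairwise disjoint.

Send each point of $A_e$ to $e$. Send every other point $v$ of the orbit to $gv$, where $g$ is the first element of $\Gamma$ with $gv\in C\cap E$. The fibers of this map are infinite. Enumerate the fiber over $e$ through the map $g\mapsto ge$, and apply the fixed isomorphism to the labels of each fiber.

This defines a measure space isomorphism $Y\times B^\Gamma\to Y\times B'^\Gamma$. The new labeling depends on $y$ only through $C$. So the isomorphism commutes with $G$ everywhere, and with $c$ whenever $y\notin E$. As $E$ is arbitrarily small, the two shifts are approximately conjugate. They are then elementarily equivalent, because the value of a sentence is continuous in the action for the uniform topology \cite[Section~3.4]{Gir}.
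\end{proof}

Our proof of Theorem~\ref{A} uses the central subgroups $Z_j$ throughout, and it leaves the following question open.

\begin{center}
\textit{Is entropy determined by the first-order theory for Bernoulli shifts of $F_2\times F_2$, or of $\mathrm{SL}_3(\Z)$?}
\end{center}

\end{document}
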